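\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ZZ}{\mathfrak{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ind}{Ind} \DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Gal}{Gal} \DeclareMathOperator{\Frob}{Frob}
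\DeclareMathOperator{\GL}{GL} \DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Br}{Br} \DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Tr}{Tr} \DeclareMathOperator{\End}{End}

\begin{document}

\title[Galois representations over radical extensions]
{Galois representations modulo $\ell$ associated to automorphic
forms over radical extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell$ be a prime, and let $K$ be a number field obtained from a
totally real or CM field by successively extracting $\ell$-th roots.
Such a field is usually neither totally real nor CM. To every
regular algebraic cuspidal automorphic representation of $\GL_n$
over $K$ we attach an $n$-dimensional mod $\ell$ representation of
$\Gal(\ov K/K)$ which agrees with the semisimplified local Langlands
correspondence at every prime not dividing $\ell$. There is no
hypothesis on the central character, on self-duality, or on the
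image.
\end{abstract}

\keywords{Galois representations, automorphic representations,
torsion cohomology, Smith theory}
\subjclass[2020]{Primary 11F80; Secondary 11F70, 11F75, 11R39}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a number field, let $\ell$ be a prime, and let $\pi$ be a
cuspidal automorphic representation of $\GL_n(\A_K)$ which is
regular algebraic in the sense of Clozel \cite{C}. Fix an
isomorphism $\C\cong\ov\Q_\ell$. For a prime $w$ of $K$ write
$\rec(\pi_w)$ for the semisimple representation of the Weil group
$W_{K_w}$ attached to $\pi_w\otimes|\det|^{(1-n)/2}$. One expects
these local parameters to come from a single $\ell$-adic
representation of $G_K=\Gal(\ov K/K)$. For $n=2$, $K$ imaginary
quadratic, and a conjugation invariant central character, Berger and
Harcos \cite{BH} proved this outside an explicit finite set of
primes, building on \cite{HST,T}. Harris--Lan--Taylor--Thorne
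\cite{HLTT} and Scholze \cite{Sch} later treated all $n$ and all
totally real or CM fields. Over these fields the semisimplified
parameters are now known to match at every prime \cite{Va,AHTW}; see
\cite{He} for torsion classes and \cite{AN,Ma} for monodromy.

The restriction on $K$ has been much harder to relax. If $K$ is a
proper extension of its largest totally real or CM subfield $F$,
then induction to $F$ repeats every weight $[K:F]$ times. The
induced representation is therefore not cohomological, while the
coherent cohomology of Shimura varieties (see \cite{GK}) requires
self-duality and allows each weight at most twice. We show that
modulo $\ell$ this obstacle can be passed for a large class of
fields. Call $K$ an \emph{$\ell$-radical extension} of $K_0$ if there
is a tower
\[K_0\subset K_1\subset\dots\subset K_s=K,\qquad K_j=K_{j-1}(\theta_j),
\quad\theta_j^\ell\in K_{j-1},\quad [K_j:K_{j-1}]=\ell.\]
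For a set $S$ of rational primes, a prime of $K$ is \emph{outside}
$S$ if its residue characteristic is not in $S$, and $G_{K,S}$ is
the largest quotient of $G_K$ unramified at all such primes.
Frobenius elements are geometric.

\begin{thm}\label{main}
Assume that $K$ is an $\ell$-radical extension of a totally real or
CM field. Let $S$ consist of the rational primes which divide
$\ell\disc(K)$ or lie below a prime where $\pi$ ramifies.
\begin{enumerate}[\rm (i)]
\item There is a continuous semisimple representation
$\ov\rho:G_{K,S}\to\GL_n(\ov\F_\ell)$ such that, for every prime
$w\nmid\ell$ of $K$, the restriction $\ov\rho|_{W_{K_w}}$ and the
reduction of $\rec(\pi_w)$ have the same semisimplification.
\item For a rational $\eps>0$ depending only on $\ell$, $n$ and
$[K:\Q]$, the representation $\ov\rho$ lifts to a continuous
$n$-dimensional determinant $D$ of $G_{K,S}$ over
$\ov\Z_\ell/\ell^\eps$, in the sense of \cite{Ch}, such that for all
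$w$ outside $S$
\[D(1-X\Frob_w)\equiv\det\bigl(1-X\rec(\pi_w)(\Frob_w)\bigr)\pmod{\ell^\eps}.\]
\end{enumerate}
\end{thm}

\begin{rem}
For $\ell=2$ the theorem covers every quadratic extension of a
totally real or CM field, and every number field constructible by
ruler and compass. For any $\ell$ it covers the fields
$\Q(2^{1/\ell^s})$, and all finite Galois $\ell$-extensions of a CM
field containing $\mu_\ell$. The set $S$ is the analogue of the
exceptional set of \cite{BH}, but in (i) only the primes above
$\ell$ are left out.
\end{rem}

\begin{rem}
We do not lift $\ov\rho$ to characteristic zero. The full
conjecture over these fields therefore remains open, and for $K$
totally real or CM the theorem is contained in the results quoted
above. The loss occurs in Theorem~\ref{smith}, which uses the
cohomology of a group of order $\ell$. On the other hand the method
applies to all torsion classes once the base of the tower contains
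an imaginary quadratic field, and it gives exact results over local
coefficient fields of characteristic $\ell$; see
Theorem~\ref{torsion} and Remark~\ref{equal}.
\end{rem}

Here is an outline of the proof, which is an induction along the
tower. Let $K=F(\theta)$ be the last step. Conjugation by $\theta$ is
an automorphism of order $\ell$ of $\GL_{n\ell}/F$ whose fixed group
is $\GL_n/K$. Smith theory then carries mod $\ell$ Hecke eigensystems
from the smaller group to the larger one. This mechanism is due to
Treumann and Venkatesh \cite{TV}, with a precursor in the work of Ash
\cite{A}, and here it takes the place of the theta lift. We apply it
to all twists by characters of a large prime order, and obtain a
family of $n\ell$-dimensional determinants of $G_F$. As in
\cite{T,BH,HLTT,Sch}, the object we want is found by comparing the
twists. To reach the ramified primes we compute the effect of the
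transfer on the Bernstein centre, by realizing each local situation
in a radical extension of CM fields, where Hevesi's theorem
\cite{He} is available on both sides.

\section{Fixed point lifts}\label{lifts}

Until Section~\ref{end} the number fields over which we work are
totally complex, and $S$ is a finite set of rational primes
containing $\ell$ and the prime divisors of the discriminant. Put
$k=\ov\F_\ell$.

Let $V$ be an $n$-dimensional $K$-vector space and $\Lambda\subset V$
a lattice. A \emph{level} is an open subgroup
$U=\prod_wU_w\subset\prod_w\GL(\Lambda_w)$ which acts trivially on
$\Lambda/\ell^2\Lambda$ and has $U_w=\GL(\Lambda_w)$ outside $S$. It
is neat. Let $\HH(V)$ be the space of families of positive definite
Hermitian forms on the archimedean completions of $V$, and put
\[\widetilde X_U=\HH(V)\times\GL(V\otimes\A_f)/U,\qquad
X_U=\GL(V)\backslash\widetilde X_U.\]
The quotient map is a covering with group $\GL(V)$. The manifold
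$X_U$ is an $\R_{>0}$-bundle over the usual locally symmetric space
and has the same cohomology. Changing $\Lambda$ only conjugates the
levels.

Let $\TT^S_{K,n}$ be the polynomial algebra over $\F_\ell$ in symbols
$T_{w,i}$, for $w$ outside $S$ and $1\le i\le n$. It acts on
$H^*(X_U,\F_\ell)$, with $T_{w,i}$ summing over the sublattices at
$w$ whose quotient is $(\OO_K/w)^i$. With $T_{w,0}=1$ and
$q_w=|\OO_K/w|$ put
\begin{equation}\label{tamagawa}
P_w(X)=\sum_{i=0}^n(-1)^iq_w^{i(i-1)/2}T_{w,i}X^i,\qquad
P_w(X)^{-1}=\sum_{m\ge0}T(w^m)X^m.
\end{equation}
By Tamagawa's identity \cite{Ta}, $T(w^m)$ acts as the sum over all
sublattices of index $q_w^m$. On an unramified $\pi_w$ the polynomial
$P_w$ acts by $\det(1-X\rec(\pi_w)(\Frob_w))$.

We use three facts about a determinant $D$ of a group
\cite[Lemma~1.12, Corollary~1.14, Lemma~2.2, Theorem~2.12]{Ch}.
First, $D$ is determined by the polynomials $D(1-Xg)$; it factors
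through any quotient group through which they factor, and it is
defined over any subring containing their coefficients. Second, over
a local ring a determinant of a product of algebras is a product of
determinants of the factors. Third, a determinant over $k$ comes from
a unique semisimple representation.

\begin{defn}
Let $\phi:\TT^S_{K,n}\to A$ be a homomorphism to a finite commutative
$\F_\ell$-algebra, or to $k$. It is \emph{cohomological} if it kills
the annihilator of $H^*(X_U,\F_\ell)$ for some level $U$. It is
\emph{Galois} if there is a continuous $n$-dimensional determinant
$D$ of $G_{K,S}$ over $A$ with $D(1-X\Frob_w)=\phi(P_w)$ for all $w$
outside $S$. For a power $Q$ of $\ell$ we write $\phi^Q$ for the
homomorphism $t\mapsto\phi(t)^Q$.

Let $A=k$, let $p\in S\setminus\{\ell\}$, and let
$\tau=\bigotimes_{w\mid p}\tau_w$ be an irreducible smooth
$k$-representation of $\prod_{w\mid p}\GL_n(K_w)$. The pair
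$(\phi,\tau)$ \emph{occurs} if, for some $U^p$, the representation
$\tau$ is a subquotient of the generalized $\phi$-eigenspace in
$\varinjlim_{U_p}H^*(X_{U^pU_p},k)$.
\end{defn}

We write $\rec(\tau_w)$ for the semisimple parameter of Vign\'eras
\cite{V2}, normalized as above. If $\tau_w$ is a constituent of the
reduction of an integral irreducible $\pi_w$, then $\rec(\tau_w)$ is
the semisimplified reduction of $\rec(\pi_w)$.

\begin{thm}\label{torsion}
Let $K$ be an $\ell$-radical extension of a CM field which contains
an imaginary quadratic field $E$.
\begin{enumerate}[\rm (a)]
\item There is a power $Q$ of $\ell$, depending only on $\ell$, $n$
and $[K:\Q]$, such that $\phi^Q$ is Galois whenever $\phi$ is
cohomological. In particular a cohomological $\phi$ with values in
$k$ has an associated semisimple representation
$\ov\rho_\phi:G_{K,S}\to\GL_n(k)$.
\item If $p\in S\setminus\{\ell\}$ splits in $E$ and $(\phi,\tau)$
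occurs, then
$(\ov\rho_\phi|_{W_{K_w}})^{\rm ss}\cong\rec(\tau_w)$ for all
$w\mid p$.
\end{enumerate}
\end{thm}

\begin{rem}\label{equal}
The exponent $Q$ does not depend on the level. So if $\phi$ has
values in $\F_q[[t]]$ and is cohomological modulo every power of $t$,
then $\phi$ itself is Galois modulo every power of $t$: apply (a)
modulo $t^{mQ}$ and take $Q$-th roots.
\end{rem}

For $K$ CM, Theorem~\ref{torsion} is known. Let $\TT_i$ be the image
of $\TT^S_{K,n}$ in $\End H^i(X_U,\F_\ell)$. Scholze
\cite[Theorem~5.4.1, Remark~5.4.6]{Sch} gives, after a cyclotomic
twist, a determinant with Frobenius polynomials $P_w$ over
$\TT_i/J_i$, where $J_i$ is nilpotent of exponent bounded in terms of
$n$ and $[K:\Q]$. His result is unconditional for our $K$ and $S$. If
$Q$ exceeds this exponent, the $Q$-th power maps $\TT_i/J_i\to\TT_i$
give a determinant over $\prod_i\TT_i$. It is defined over the image
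of $\TT^S_{K,n}$, and (a) follows. Part (b) is Hevesi's theorem
\cite[Theorem~1.6 and its corollary]{He}, applied with the primes
above $S$ as the bad set and those above $S\setminus\{p\}$ as the
avoided set.

Sections~\ref{lifts}--\ref{ramified} carry out the inductive step.
Thus let
\[K=F(\theta),\qquad\theta^\ell=a\in F,\qquad[K:F]=\ell,\]
and assume Theorem~\ref{torsion} for $F$, in all ranks and for all
$S$. For $w\mid v$ let $d_w$ be the residue degree of $w$ over $F$.

Consider the $F$-groups $G=\GL_F(V)$ and $H=\GL_K(V)$. Conjugation by
$\theta$ is an automorphism $\sigma$ of $G$ of order $\ell$, and
$G^\sigma=H$. If $v$ is outside $S$, it is unramified in $K$, so some
$\theta_v\in\theta F_v^\times$ has $\theta_v^\ell\in\OO_{F_v}^\times$.
As $v\nmid\ell$, the ring $\OO_{F_v}[\theta_v]$ is the maximal order
of $K\otimes_FF_v$. Hence $\GL_{\OO_{F_v}}(\Lambda_v)$ is
$\sigma$-stable, $\sigma$ acts on lattices through $\theta_v$, and the
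fixed lattices are those stable under $\OO_K$.

Let $U$ be a level for $H$. Choose a multiple $m$ of $\ell^2$,
composed of primes in $S$, such that the principal congruence
subgroup $U(m)$ of $G$ defined by $\Lambda$ meets $H(\A_f)$ inside
$U$. The group $U$ normalizes $U(m)$ and commutes with $\theta$.
Therefore
\[U_G=U\cdot\bigcap_j\sigma^jU(m)\]
is a $\sigma$-stable level for $G$ with $U_G\cap H(\A_f)=U$. Write
$X_G=X_{U_G}$ and $X_H=X_U$. At each complex place of $F$ let
$\sigma$ act on Hermitian forms by
$(\sigma h)(x)=|a|^{2/\ell}h(\theta^{-1}x)$. This defines an action of
order $\ell$ on $\widetilde X_G$, which descends to $X_G$.

\begin{lem}\label{fixed}
$X_H$ is a union of connected components of $X_G^\sigma$.
\end{lem}

\begin{proof}
A form is fixed exactly when the eigenspaces of $\theta$ are
orthogonal. So the fixed forms make up $\HH(V)$, with $V$ viewed over
$K$, and $\widetilde X_H$ is open and closed in
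$\widetilde X_G^\sigma$. The preimage of $X_G^\sigma$ is the disjoint
union of the relatively open sets $\{x:\sigma x=\gamma x\}$, for
$\gamma\in G(F)$. Thus $\widetilde X_H$ is a union of components of
this preimage, and it covers a union of components of $X_G^\sigma$.
Finally, if $x$ and $\gamma x$ are both fixed, then
$\sigma(\gamma)x=\gamma x$, so $\gamma\in H(F)$.
\end{proof}

Call a prime $v$ of $F$ \emph{plain} if
$(G(F_v)/U_{G,v})^\sigma=H(F_v)/U_v$. We saw that the primes outside
$S$ are plain. So is a prime $v\mid p$, $p\ne\ell$, at which
$U_{G,v}$ is a pro-$p$ group, because then
$H^1(\langle\sigma\rangle,U_{G,v})$ is trivial. The next result is
that of Treumann and Venkatesh \cite{TV}. We include a proof in order
to record the exponent.

\begin{thm}\label{smith}
Let $f_1,\dots,f_b$ be $\sigma$-invariant elements of the Hecke
algebras over $k$ of $(G(F_v),U_{G,v})$ at plain primes $v$, and let
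$t$ be a noncommutative polynomial. If $t(f_1,\dots,f_b)$ kills
$H^*(X_G,k)$, then $t(f_1|_H,\dots,f_b|_H)^{\delta+1}$ kills
$H^*(X_H,k)$, where $\delta=\dim X_G$.
\end{thm}

\begin{proof}
By linearity we may assume that each $f=f_i$ is the characteristic
function of a $\sigma$-stable set $\Delta\subset G(F_v)$. Let $Y$ be
the quotient by $G(F)$ of the space of pairs
$(x,x')\in\widetilde X_G^2$ which differ only at $v$ and have
relative position in $\Delta$. Then $\pr_1:Y\to X_G$ is a finite
covering, and $f$ acts on singular cochains by the
$\sigma$-equivariant map $\pr_{1*}\pr_2^*$. So $f$ acts on the
equivariant cohomology $H^*_\sigma(X_G,k)$ and on the spectral
sequence
\[H^i(\langle\sigma\rangle,H^{i'}(X_G,k))\Longrightarrow H^{i+i'}_\sigma(X_G,k).\]
There are at most $\delta+1$ nonzero rows. Hence
$t(f_1,\dots,f_b)^{\delta+1}$ kills $H^*_\sigma(X_G,k)$.

Fix $j>\delta$. The action is free off $X_G^\sigma$, so
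$H^{j+1}_\sigma(X_G,X_G^\sigma;k)=0$. By Lemma~\ref{fixed} and the
K\"unneth formula, restriction gives a surjection
\begin{equation}\label{res}
H^j_\sigma(X_G,k)\longrightarrow H^j_\sigma(X_H,k)\cong\bigoplus_iH^i(X_H,k).
\end{equation}
As $v$ is plain, $\pr_1^{-1}(X_H)=Y_H\sqcup Y'$, where $Y_H$ is the
correspondence defined by $f|_H$ and $\sigma$ acts freely on $Y'$.
The contribution of $Y'$ to $\pr_{1*}$ factors through
$H^j_\sigma(Y',k)=H^j(Y'/\sigma,k)=0$. Thus \eqref{res} intertwines
$f$ with $f|_H$, and the theorem follows.
\end{proof}

Define a homomorphism $\Br:\TT^S_{F,n\ell}\to\TT^S_{K,n}$ by
\begin{equation}\label{br}
\Br P_v(X)=\prod_{w\mid v}P_w(X^{d_w}).
\end{equation}
By \eqref{tamagawa} it sends $T(v^m)$ to the sum of the products
$\prod_{w\mid v}T(w^{m_w})$ with $\sum d_wm_w=m$. This is the sum over
the $\OO_K$-stable sublattices of index $q_v^m$, that is,
$T(v^m)|_H$. The $T(v^m)$ generate $\TT^S_{F,n\ell}$, so
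Theorem~\ref{smith} gives the lift we need.

\begin{lem}\label{lift}
If $\phi:\TT^S_{K,n}\to A$ is cohomological, then so is
$(\phi\circ\Br)^{Q}$ for every power $Q$ of $\ell$ exceeding
$\delta=n^2\ell^2[F:\Q]/2$.\qed
\end{lem}

\section{\texorpdfstring{$n\ell$}{nl}-dimensional Galois representations of \texorpdfstring{$F$}{F}}\label{big}

We first record two sources of cohomological homomorphisms. Id\`ele
class characters of finite order are identified with Galois
characters, uniformizers corresponding to Frobenius elements.

\begin{lem}\label{cusp}
Let $\pi$ be regular algebraic, cuspidal and unramified outside $S$.
Its Hecke eigenvalues lie in the ring of integers $\OO$ of a finite
extension of $\Q_\ell$, and they define a cohomological homomorphism
$\phi_\pi:\TT^S_{K,n}\to\OO/\ell$. Let $\ov\phi_\pi$ be its reduction
to $k$. For $p\in S\setminus\{\ell\}$ the representation $\pi_p$ is
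integral, and $(\ov\phi_\pi,\tau)$ occurs for every constituent
$\tau$ of its reduction.
\end{lem}

\begin{proof}
By \cite[\S3.5]{C} the finite part of $\pi$ embeds in the cohomology
of the tower of the $X_U$ with coefficients in an algebraic local
system. Choose an $\OO$-lattice $\VV$ in this system, and a level $U$
with $\pi^U\ne0$ which acts trivially on $\VV/\ell$. Let $\mathcal M$
be $H^*(X_U,\VV)$ modulo torsion. Then $\mathcal M/\ell$ is a Hecke
subquotient of a sum of copies of $H^*(X_U,\F_\ell)$. An integral
Hecke operator which kills the latter maps $\mathcal M$ into
$\ell\mathcal M$, so its eigenvalues are divisible by $\ell$. This
proves the first assertion. For the second, pass to the limit over
$U_p$ and intersect $\varinjlim\mathcal M$ with a copy of $\pi_p$
coming from $\pi$. The result is a saturated lattice, whose reduction
embeds in that of $\varinjlim\mathcal M$.
\end{proof}

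For a character $\chi$ of $G_K$ with values in a finite subfield
$k_1$ of $A$, let $S_\chi$ be the union of $S$ and the primes below
the ramification of $\chi$. Define $\phi_\chi:\TT^{S_\chi}_{K,n}\to A$
by $\phi_\chi(T_{w,i})=\chi(w)^i\phi(T_{w,i})$, where
$\chi(w)=\chi(\Frob_w)$.

\begin{lem}\label{twist}
If $\phi$ is cohomological, so is $\phi_\chi$. If $(\phi,\tau)$
occurs, so does $(\phi_\chi,\tau\otimes(\chi_p\circ\det))$.
\end{lem}

\begin{proof}
Put $U'_w=U_w\cap\ker(\chi_w\circ\det)$. The index $[U:U']$ is prime
to $\ell$, so $H^*(X_U,k_1)$ embeds in $H^*(X_{U'},k_1)$.
Multiplication by the locally constant function $\chi\circ\det$ is an
automorphism of the latter. It turns $T_{w,i}$ into
$\chi(w)^iT_{w,i}$, and in the limit over $U_p$ it twists the action
at $p$ by $\chi_p\circ\det$.
\end{proof}

Now fix a cohomological $\phi:\TT^S_{K,n}\to A$. To prove
Theorem~\ref{torsion}(a) we may assume that $A$ is finite and local,
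with coefficient field $\kappa\subset A$. Let $k_0$ be a finite field
over which all polynomials in $\kappa[X]$ of degree at most $n\ell$
split. Choose a prime
\[r>\max(n,\ell,|k_0|),\]
so that $r$ is odd and $\mu_r\cap k_0^\times=1$. We replace $A$ by
$A\otimes_\kappa k_0(\mu_r)$. This is harmless, since a Galois
determinant is defined over the ring generated by its Frobenius
polynomials. Until the end of Section~\ref{small}, a \emph{character}
is a continuous homomorphism $\chi:G_K\to\mu_r$.

By Lemmata~\ref{twist} and \ref{lift} and the inductive hypothesis,
there is a power $Q_0$ of $\ell$, depending only on $\ell$, $n$ and
$[K:\Q]$, such that $(\phi_\chi\circ\Br)^{Q_0}$ is Galois for every
$\chi$. The map $\chi\mapsto\chi^{Q_0}$ permutes the characters and
preserves $S_\chi$. So, putting $R_w=\phi^{Q_0}(P_w)\in A[X]$, we
obtain for each $\chi$ a continuous $n\ell$-dimensional determinant
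$D_\chi$ of $G_{F,S_\chi}$ with
\begin{equation}\label{Dchi}
D_\chi(1-X\Frob_v)=\prod_{w\mid v}R_w\bigl(\chi(w)X^{d_w}\bigr)
\qquad(v\text{ outside }S_\chi).
\end{equation}
Since $T_{w,n}$ acts invertibly, $R_w$ has degree $n$ and a unit as
leading coefficient. Modulo the maximal ideal, the inverse roots of
$R_w(X^{d_w})$ lie in $k_0^\times$.

\section{Compatibility of twists}

We shall show that the individual factors in \eqref{Dchi} depend
continuously on Frobenius. For a rational prime $p\notin S$ let
$\II_p$ be the closed normal subgroup of $G_F$ generated by the
inertia groups above $p$. These groups topologically generate the
kernel $\II$ of $G_F\to G_{F,S}$. The first lemma holds for any
number field $F$, and we shall use it twice.

\begin{lem}\label{glue}
Suppose given open sets $O_i\subset G_F$, locally constant functions
$f_i$ on $O_i$, and finite sets $S_i\supset S$, such that
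\begin{enumerate}[\rm 1.]
\item $O_i$ and $f_i$ are invariant under $\II_p$ for $p\notin S_i$;
\item $f_i=f_j$ on $O_i\cap O_j$;
\item for each finite $S'\supset S$ there are an index $m$ and a
prime $p\notin S'$ with $S_m\cap S'=S$ and $O_m\II_p=G_F$.
\end{enumerate}
Then all the $f_i$ come from one locally constant function on
$G_{F,S}$.
\end{lem}

\begin{proof}
By 3 some $O_m$ maps onto $G_{F,S}$, and the projection is open. So
it is enough to prove $f_i(g)=f_j(g')$ when $g\in O_i$ and
$g'\in O_j\cap g\II$. After moving $g'$ slightly we may assume that
$g^{-1}g'\in\prod_{p'\in S'\setminus S}\II_{p'}$ for a finite set
$S'\supset S_i\cup S_j$. Take $m$ and $p$ as in 3, and $t\in\II_p$
with $gt\in O_m$. Using 1 and 2 alternately,
\[f_i(g)=f_i(gt)=f_m(gt)=f_m(g't)=f_j(g't)=f_j(g').\qedhere\]
\end{proof}

Let $\Omega=G_F/G_K$, a set of $\ell$ elements on which $\II$ acts
trivially. For $g\in G_F$ and $x=sG_K\in\Omega$ let $d=d(g,x)$ be the
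length of the $g$-orbit of $x$. As $d<r$, there is a unique
$\xi_\chi(g,x)\in\mu_r$ with
\[\xi_\chi(g,x)^d=\chi(s^{-1}g^ds).\]
It depends only on $g$ and the orbit of $x$. The definition gives
$\xi_\chi(g^j,x)=\xi_\chi(g,x)^j$, and
\begin{equation}\label{shift}
\xi_\chi(gt,x)^d=\xi_\chi(g,x)^d\prod_{j=0}^{d-1}\xi_\chi(t,g^jx)\qquad(t\in\II).
\end{equation}
The map $t\mapsto\xi_\chi(t,\cdot)$ is a $G_F$-equivariant
homomorphism $\II\to\mu_r^\Omega$. If $g$ is a Frobenius element at a
prime $v$ outside $S_\chi$, its orbits correspond to the primes
$w\mid v$. For $x$ in the orbit belonging to $w$ we then have
$d=d_w$, and $s^{-1}g^ds$ is a Frobenius element at $w$.

We say that $\chi$ \emph{separates} $g$ if $\xi_\chi(g,\cdot)$ takes
different values on different orbits of $g$.

\begin{lem}\label{chars}
\begin{enumerate}[\rm 1.]
\item If $v$ is outside $S$, there is a character $\chi$, with $v$
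outside $S_\chi$, which separates the Frobenius elements at $v$.
\item For each finite $S'\supset S$ there are a prime $p\notin S'$ and
a character $\chi$ with $S_\chi\cap S'=S$ such that
$\II_p\to\mu_r^\Omega$ is onto. Every coset $g\II_p$ then contains an
element separated by $\chi$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $r$ is an odd prime, the Grunwald--Wang theorem lets us
prescribe $\chi$ at finitely many primes. For 1, take $\chi$
unramified above the residue characteristic of $v$, with
$\chi(w)=\zeta_w^{d_w}$ for distinct $\zeta_w\in\mu_r$. For 2, take
$p\equiv1\pmod r$ completely split in $K$, and take $\chi$ unramified
above $S'$ and ramified at exactly one prime of $K$ above $p$. A
suitable inertia group maps onto one factor of $\mu_r^\Omega$, and its
conjugates map onto the others. The last statement follows from
\eqref{shift}.
\end{proof}

\begin{lem}\label{factor}
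There is a locally constant function $(g,x)\mapsto R(g,x;X)\in A[X]$
on $G_{F,S}\times\Omega$ such that
\begin{equation}\label{Rfrob}
R(\Frob_v,x;X)=R_w(X^{d_w})
\end{equation}
for every $v$ outside $S$ and every $x$ in the orbit belonging to
$w\mid v$. For all characters $\chi$ and all $g\in G_F$,
\begin{equation}\label{prod}
D_\chi(1-Xg)=\prod_{x\in\langle g\rangle\backslash\Omega}R\bigl(g,x;\xi_\chi(g,x)X\bigr).
\end{equation}
\end{lem}

\begin{proof}
Let $O_\chi$ be the open set of elements separated by $\chi$. Let
$g\in O_\chi$ and $\xi=\xi_\chi(g,x)$. By Hensel's lemma,
$D_\chi(1-Xg)$ has a well-defined factor with constant term $1$
collecting the inverse roots whose reductions lie in
$\xi k_0^\times$. Substitute $X/\xi$ for $X$ in this factor, and call
the result $R_\chi(g,x;X)$. It is locally constant in $g$. By
\eqref{Dchi} it satisfies \eqref{Rfrob} at the Frobenius elements in
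$O_\chi$ of primes outside $S_\chi$, because the cosets
$\xi k_0^\times$ attached to different orbits are disjoint.

Apply Lemma~\ref{glue} to the functions
$g\mapsto(R_\chi(g,x;X))_{x\in\Omega}$ and the sets $S_\chi$.
Condition~1 holds by \eqref{shift}, condition~2 by the Chebotarev
density theorem, and condition~3 by Lemma~\ref{chars}.2. This gives
$R$, and Lemma~\ref{chars}.1 gives \eqref{Rfrob} for every $v$ outside
$S$. Both sides of \eqref{prod} are locally constant, and they agree
on a dense set of Frobenius elements.
\end{proof}

By density, $R(g,x;X)$ has constant term $1$ and degree $n\,d(g,x)$,
its residual inverse roots lie in $k_0^\times$, and
$R(sgs^{-1},sx;X)=R(g,x;X)$ for all $s\in G_F$.

\section{\texorpdfstring{$n$}{n}-dimensional Galois representations of \texorpdfstring{$K$}{K}}\label{small}

Let $x_0\in\Omega$ be the trivial coset.

\begin{lem}\label{det}
There is a continuous $n$-dimensional determinant $D$ of $G_{K,S}$
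over $A$ with $D(1-Xh)=R(h,x_0;X)$ for all $h$.
\end{lem}

\begin{proof}
Take $\chi$ as in Lemma~\ref{chars}.2, and let $\II_0$ be the kernel
of the surjection $\II\to\mu_r^\Omega$. By \eqref{shift} and
\eqref{prod}, $D_\chi$ factors through $G_F/\II_0$. Let $\zeta$
generate $\mu_r$, and let $t\in\II/\II_0$ have coordinate $\zeta$ at
$x_0$ and $1$ elsewhere. Then $t$ has order $r$ and is central in
$G_K/\II_0$. The idempotents $r^{-1}\sum_j\eta^{-j}t^j$, for
$\eta\in\mu_r$, decompose $A[G_K/\II_0]$ as a product. So the
restriction of $D_\chi$ to $G_K$ is a product of determinants
$D^\eta$, and
\[D_\chi(1-Xht^j)=\prod_\eta D^\eta(1-\eta^jXh)\qquad(h\in G_K).\]

Taking $g=1$ in \eqref{prod} shows that each $R(1,x;X)$ reduces to
$(1-X)^n$. Taking $g=t$ then shows that $D_\chi(1-Xt)$ reduces to
$(1-\zeta X)^n(1-X)^{n(\ell-1)}$. Hence $D^\zeta$ has dimension $n$,
and $D^\eta$ has dimension $0$ for $\eta\ne1,\zeta$. Now
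\eqref{prod} for $g=ht^j$ reads
\[D^\zeta(1-YXh)\,D^1(1-Xh)=R\bigl(h,x_0;Y\chi(h)X\bigr)\,R'(h;X),\qquad Y=\zeta^j,\]
where $R'(h;X)$, the product over the other orbits, is independent
of $j$. Both sides have degree at most $n<r$ in $Y$, and the
differences of the $\zeta^j$ are units. So this is an identity in the
variable $Y$. Putting $Y=0$ gives $D^1(1-Xh)=R'(h;X)$. We cancel this
factor and put $Y=\chi(h)^{-1}$. Thus $D=D^\zeta\otimes\chi^{-1}$ has
the stated polynomials, and so it is continuous and factors through
$G_{K,S}$.
\end{proof}

If $d_w=1$, then \eqref{Rfrob} already gives $D(1-X\Frob_w)=R_w$. The
primes of higher degree need one more comparison.

\begin{lem}\label{inert}
For every $w$ outside $S$ we have
$D(1-X\Frob_w)^{d_w}=R_w(X)^{d_w}$.
\end{lem}

\begin{proof}
Let $g$ be a Frobenius element at the prime below $w$, let $x$ be in
the orbit belonging to $w$, and let $\chi$ separate $g$. Put $d=d_w$
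and $\xi=\xi_\chi(g,x)$. Write $Y^d-1=\prod_j(Y-\omega_j)$ over $k_0$.
By multiplicativity,
\[D_\chi(1-X^dg^d)=\prod_{j=1}^dD_\chi(1-\omega_jXg).\]
Expand both sides by \eqref{prod}, and take the Hensel factor whose
residual inverse roots have $d$-th power in $\xi^dk_0^\times$. Only
the $g$-orbit of $x$ contributes. On the right we get
$R_w(\xi^dX^d)^d$. On the left we get
\[\prod_{y\in\langle g\rangle x}R(g^d,y;\xi^dX^d)=D(1-\xi^dX^d\Frob_w)^d,\]
because for $y=sG_K$ we have $R(g^d,y;X)=R(s^{-1}g^ds,x_0;X)$.
\end{proof}

If $d_w<\ell$, then $d_w$ is invertible in $A$, and we conclude that
$D(1-X\Frob_w)=R_w$. If $d_w=\ell$, the coefficients of these two
polynomials have the same $\ell$-th powers. So the image of $D$ under
the $\ell$-th power map of $A$ shows that $\phi^{\ell Q_0}$ is Galois.
This proves Theorem~\ref{torsion}(a) for $K$.

\section{Compatibility at the ramified primes}\label{ramified}

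Let $p\in S\setminus\{\ell\}$ split in $E$, let $v\mid p$ be a prime
of $F$, and put $L=F_v$. In the local part of the argument $V$ may be
any finitely generated module $\bigoplus_{w\mid v}V_w$ over
$K\otimes_FL=\prod_{w\mid v}K_w$, and
\[G=\GL_L(V),\qquad H=G^\sigma=\prod_{w\mid v}\GL_{K_w}(V_w).\]
Let $\ZZ(G)$ be the Bernstein centre over $k$, that is, the ring of
endomorphisms of $C_c^\infty(G,k)$ commuting with left and right
translations. Fix $g\in W_L$ outside the inertia group. By Helm and
Moss \cite{HM} there is a polynomial $Z(X)$ with coefficients in the
Bernstein centre over $W(k)$ which acts on each irreducible
representation $\tau'$ of $G$, over $\ov\Q_\ell$ or over $k$, by
$\det(1-X\rec(\tau')(g))$.

Normalize $k$-valued Haar measures on $G$ and $H$ so that one
$\sigma$-stable open pro-$p$ subgroup and its fixed group have volume
$1$. Every smaller $\sigma$-stable open subgroup $U$ satisfies
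$(G/U)^\sigma=H/U^\sigma$, and the other orbits of $\sigma$ on $G/U$
have $\ell$ elements. Hence $U$ and $U^\sigma$ have the same volume in
$k$, and
\begin{equation}\label{integral}
\int_Gf=\int_Hf\qquad\text{for }f\in C_c^\infty(G,k)^\sigma.
\end{equation}
The same holds with $G$ replaced by a $\sigma$-stable unipotent
radical. By \eqref{integral}, restriction
$C_c^\infty(G,k)^\sigma\to C_c^\infty(H,k)$ respects convolution. It
is onto, since $1_{hU}$ restricts to $1_{hU^\sigma}$. An element
$z\in\ZZ(G)$ commutes with $\sigma$ and preserves the kernel, because
$zf=(ze_U)*f$ for the idempotent $e_U$ of a small $U$. We get a ring
homomorphism
\[\Br:\ZZ(G)\to\ZZ(H),\qquad\Br(z)(f|_H)=(zf)|_H.\]
This map was introduced by Feng \cite{F1}, who relates it to the
Fargues--Scholze parameters in \cite{F1,F2}. We need it explicitly in
our case. For an irreducible $k$-representation
$\tau=\bigotimes_{w\mid v}\tau_w$ of $H$, let $B_\tau(X)\in k[X]$ be
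the polynomial by which $\Br Z(X)$ acts, and put
\[C_\tau(X)=\det\Bigl(1-Xg\Bigm|\bigoplus_{w\mid v}\Ind_{K_w}^L\rec(\tau_w)\Bigr).\]
Three lemmata will show that $B_\tau=C_\tau$.

\begin{lem}\label{levi}
Let $V=\bigoplus_jV_j$ with $\theta V_j=V_j$, let $\PP=MN\subset G$ be
the corresponding block upper triangular subgroup, and put
$e_j=\sum_{i>j}\dim_LV_i$. If $\tau$ is a subquotient of the
unnormalized induction $\Ind_{\PP\cap H}^H(\bigotimes_j\tau_j)$, with
$\tau_j$ irreducible, then
\[B_\tau(X)=\prod_jB_{\tau_j}(|g|^{-e_j}X),\qquad
C_\tau(X)=\prod_jC_{\tau_j}(|g|^{-e_j}X).\]
\end{lem}

\begin{proof}
In our normalization, the constituents of
$\Ind_\PP^G(\bigotimes_j\tau'_j)$ have parameter
\begin{equation}\label{recind}
\bigoplus_j\rec(\tau'_j)\otimes|\cdot|^{-e_j}.
\end{equation}
Put $f_\PP(m)=\int_Nf(mn)\,dn$. An element $z$ of the centre of $G$
acts on all unnormalized Jacquet modules as an element $z_M$ of the
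centre of $M$ if and only if
\begin{equation}\label{constant}
(zf)_\PP=z_Mf_\PP\qquad\text{for all }f.
\end{equation}
Indeed, it suffices to test the left regular representation, whose
Jacquet module is separated by the $\PP$-equivariant map
$f\mapsto f_\PP$ and its right translates. By Frobenius reciprocity
$z$ then acts as $z_M$ on induced representations.

Take $z=Z(X)$ and $z_M=\prod_jZ_j(|g|^{-e_j}X)$, where $Z_j$ belongs to
$\GL_L(V_j)$. Then \eqref{constant} holds in characteristic zero by
\eqref{recind} and Bernstein's theory, hence over $W(k)$, hence over
$k$. Apply it to $\sigma$-invariant $f$ and restrict to $M\cap H$. By
\eqref{integral} for $N$ we obtain \eqref{constant} for $\PP\cap H$,
$\Br z$ and $\Br z_M$. This proves the formula for $B_\tau$.

For $C_\tau$ we apply \eqref{recind} over each $K_w$. It remains to
check that
\[q_w^{\dim_LV'}\equiv q_w^{\dim_{K_w}V'_w}\pmod\ell\]
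for every module $V'$. This is clear if $q_w\equiv1$, and it is
Fermat's congruence if $[K_w:L]=\ell$. In the remaining case $K_w=L$,
and every other factor of $K\otimes_FL$ is $L(\mu_\ell)$, whose degree
is the order of $q_w$ modulo $\ell$.
\end{proof}

For a representation $\tau$ of $\prod_{w\mid p}\GL_n(K_w)$, the
polynomials $B_\tau$ and $C_\tau$ refer to its factors above $v$.

\begin{lem}\label{global}
If $(\phi,\tau)$ occurs over $K$, then
$B_\tau(X)=\det(1-Xg\mid\Ind_K^F\ov\rho_\phi)$.
\end{lem}

\begin{proof}
Choose $U$ acting trivially on $\Lambda/p\Lambda$, with
$\tau^{U_p}\ne0$, and take $p\mid m$ in the construction of $U_G$.
Then $U_{G,p}$ is a pro-$p$ group and $v$ is plain. An element
$z\in\ZZ(G)$ acts on $H^*(X_G,k)$ as the $\sigma$-invariant Hecke
operator $z1_{U_{G,v}}$, which restricts to $\Br(z)1_{U_v}$. Let
$\omega_\tau$ be the character of $\ZZ(H)$ on $\tau$. Taking
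$U_p$-invariants is exact, so $\phi\otimes\omega_\tau$ is an
eigensystem in $H^*(X_H,k)$. By Theorem~\ref{smith}, the character
$(\phi\circ\Br)\otimes(\omega_\tau\circ\Br)$ of
$\TT^S_{F,n\ell}\otimes\ZZ(G)$ kills the annihilator of $H^*(X_G,k)$,
so it is an eigensystem there. Hence some pair $(\phi\circ\Br,\tau')$
occurs over $F$, with $Z(X)$ acting on $\tau'_v$ by $B_\tau(X)$. By
\eqref{br}, $\ov\rho_{\phi\circ\Br}$ is the semisimplification of
$\Ind_K^F\ov\rho_\phi$. Now apply Theorem~\ref{torsion}(b) for $F$.
\end{proof}

\begin{lem}\label{local}
We have $B_\tau=C_\tau$ for all $V$ and all irreducible $\tau$.
\end{lem}

\begin{proof}
Suppose first that $V$ is free, say of rank $n'$, and that every
$\tau_w$ is supercuspidal. Choose a totally real field of even degree
with a completion isomorphic to $L$, and let $F'$ be its compositum
with $E$. Then $F'$ has a prime $v'\ne\ov{v'}$ with $F'_{v'}=L$. By
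weak approximation there is $a'=b/\ov b\in F'$ which lies in
$aL^{\times\ell}$ at $v'$ and has valuation $1$ at some other prime.
Let $K'=F'(\theta')$ with $\theta'^\ell=a'$. All complex conjugates
of $\theta'$ have modulus $1$, so $K'$ is a CM field, with conjugation
$\theta'\mapsto\theta'^{-1}$. At $v'$ the extension $K'/F'$ gives the
same $G$, $H$ and $\sigma$ as before.

We claim that some pair $(\phi,\tau'')$ occurs over $K'$ in which
$\tau''$ has the factors $\tau_w$ above $v'$. Each $\tau_w$ lifts to a
supercuspidal representation $\tilde\tau_w$ over $\ov\Q_\ell$
\cite[III.5.10]{V1}. The primes $w\mid v'$ are split over the maximal
totally real subfield $K'^+$, and no two are conjugate. As
$[K'^+:\Q]$ is even, there is a totally definite unitary group in
$n'$ variables for $K'/K'^+$ which is quasi-split at all finite
primes. At sufficiently small level away from $p$, its automorphic
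forms contain every smooth irreducible representation of any given
compact open subgroup at $p$. They therefore contain the types
\cite{BK} of the $\tilde\tau_w$. Base change \cite[Corollaire~5.3]{La}
yields a regular algebraic representation of $\GL_{n'}(\A_{K'})$
whose component at each $w\mid v'$ is an unramified twist of
$\tilde\tau_w$; in particular it is cuspidal. The claim follows from
Lemma~\ref{cusp}, after removing the unramified twists by
Lemma~\ref{twist} and the Grunwald--Wang theorem.

Theorem~\ref{torsion} is known for both $F'$ and $K'$. So
Lemma~\ref{global} applies to $K'/F'$, and together with
Theorem~\ref{torsion}(b) for $K'$ it gives $B_\tau=C_\tau$.

Next let $V=V_w$ for a single $w$, with $\tau_w$ supercuspidal.
Choose supercuspidal representations $\tau_{w'}$ of the same rank at
the other primes above $v$. The first case and Lemma~\ref{levi} give
\[\prod_{w'\mid v}B_{\tau_{w'}}(c_{w'}X)=\prod_{w'\mid v}C_{\tau_{w'}}(c_{w'}X)\]
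with constants $c_{w'}\in k^\times$ independent of the
representations. Twisting $\tau_w$ by $\nu\circ\det_L$, for an
unramified character $\nu$ of $L^\times$, replaces $X$ by $\nu(g)X$ in
both $B_{\tau_w}$ and $C_{\tau_w}$. As $g$ is not in the inertia group,
$\nu(g)$ can be any element of $k^\times$. So the rational function
$B_{\tau_w}/C_{\tau_w}$ is invariant under scaling, and it equals its
value $1$ at $X=0$.

In general $\tau$ is a subquotient of a representation induced from
a supercuspidal one, and Lemma~\ref{levi} finishes the proof.
\end{proof}

We can now prove Theorem~\ref{torsion}(b) for $K$. Let $(\phi,\tau)$
occur, and put $\varrho_w=\rec(\tau_w)$ and
$\varrho'_w=\ov\rho_\phi|_{W_{K_w}}$. Any smooth characters
$\chi_w:K_w^\times\to k^\times$, for $w\mid v$, are the components of
a global character of finite order. By Lemmata~\ref{twist},
\ref{global} and \ref{local}, the representations
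\begin{equation}\label{two}
\bigoplus_{w\mid v}\Ind_{K_w}^L(\varrho_w\otimes\chi_w)\qquad\text{and}\qquad
\bigoplus_{w\mid v}\Ind_{K_w}^L(\varrho'_w\otimes\chi_w)
\end{equation}
have the same characteristic polynomials outside the inertia group.
Their images are finite, so this holds on all of $W_L$, and they have
the same semisimplification.

Choose a finite Galois extension $L'/L$ containing all $K_w$ such
that $W_{L'}$ acts trivially in all $\varrho_w$ and $\varrho'_w$. Fix
$w$, and take $\chi_{w'}=1$ for $w'\ne w$. Let $\psi:L\to k^\times$ be a
nontrivial smooth additive character, and choose $\chi_w$ with
\[\chi_w(\exp y)=\psi\bigl(\Tr_{K_w/L}(p^{-m}\theta y)\bigr)\]
for $y$ in a fixed small lattice of $K_w$. The character
$\chi_w\circ N_{L'/K_w}$ is given near $1$ by the same formula with
$\Tr_{L'/L}$. Its conjugates are obtained by replacing $\theta$ with
its conjugates over $L$. Since $K_w=L(\theta)$, for large $m$ these
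$[K_w:L]$ characters of $W_{L'}$ are distinct and nontrivial. Now
$W_{L'}$ acts semisimply on both representations in \eqref{two}, and
its $\chi_w$-eigenspaces are the $W_{K_w}$-modules
$\varrho_w\otimes\chi_w$ and $\varrho'_w\otimes\chi_w$. Hence
$\varrho_w\cong(\varrho'_w)^{\rm ss}$. This completes the induction,
and with it the proof of Theorem~\ref{torsion}.

\section{End of proof}\label{end}

Let $K$, $\pi$ and $S$ be as in Theorem~\ref{main}, and let $K_0$ be
the base of the tower. It remains to dispense with the imaginary
quadratic subfield. We do so by varying it, a device which goes back
to Blasius and Ramakrishnan \cite{BR}.

For each prime $p\equiv3\pmod4$ not in $S$ put $E=\Q(\sqrt{-p})$ and
$S_E=S\cup\{p\}$. The quadratic extension $KE/K$ ramifies above $p$,
where $\pi$ is unramified. So the base change $\pi_{KE}$ is cuspidal
\cite{AC}; it is also regular algebraic and unramified outside $S_E$.
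The field $KE$ is an $\ell$-radical extension of the CM field $K_0E$.
By Lemma~\ref{cusp} and Theorem~\ref{torsion}(a), the homomorphism
$(\phi_{\pi_{KE}})^Q$ is Galois, with $Q$ depending only on $\ell$, $n$
and $[K:\Q]$. Put $\eps=1/Q$. The $Q$-th power map is an isomorphism
$\ov\Z_\ell/\ell^\eps\to\ov\Z_\ell/\ell$. We thus obtain a continuous
determinant $D_E$ of $G_{KE,S_E}$ over $\ov\Z_\ell/\ell^\eps$ whose
Frobenius polynomials are the Hecke polynomials of $\pi_{KE}$.

Apply Lemma~\ref{glue}, over $K$, to the functions
$h\mapsto D_E(1-Xh)$ on the open sets $G_{KE}$. Condition~1 is clear.
Condition~2 holds by the Chebotarev density theorem, since at a prime
of $K$ split in $KEE'$ both functions give the Hecke polynomial of
$\pi$. For condition~3 take any $p\equiv3\pmod4$ not in $S'$. As each
$G_{KE}$ maps onto $G_{K,S}$, all the $D_E$ come from one continuous
determinant $D$ of $G_{K,S}$. Let $\ov\rho$ be the semisimple
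representation attached to its reduction.

Let $w\nmid\ell$ be a prime of $K$, and choose $E$ so that the residue
characteristic of $w$ splits in $E$. At a prime above $w$, the field
$KE$ has completion $K_w$ and $\pi_{KE}$ has component $\pi_w$. If $w$
is outside $S$, the defining property of $D_E$ gives the congruence in
(ii). In all cases, after adding the residue characteristic of $w$ to
$S_E$, Lemma~\ref{cusp} and Theorem~\ref{torsion}(b) give
$(\ov\rho|_{W_{K_w}})^{\rm ss}\cong\rec(\tau_w)$ for a constituent
$\tau_w$ of the reduction of $\pi_w$. This is (i), and
Theorem~\ref{main} is proved.

\end{document}
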